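\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notations}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Exact proximity gaps of explicit Reed--Solomon codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Reed--Solomon codes, over fields of polynomial size and of any
fixed characteristic, which have proximity gaps up to capacity. Away from a
discrete set of radii we compute their mutual correlated agreement error
exactly, and show that no other evaluation set has a smaller one. The proof rests
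on a bound for dependencies like those which cause degeneration of discriminantal
arrangements. As an application, we obtain the same exact value for random
Reed--Solomon codes.
\end{abstract}

\maketitle

\section{Introduction}

In 2020, Ben-Sasson, Carmon, Ishai, Kopparty and Saraf (\cite{BCIKS}) showed
that Reed--Solomon codes have {\it proximity gaps}: on a line in the space of
words, either all points are close to the code or very few are. For a code of
length $n$, dimension $k$ and rate $R=k/n$ over $\FF_q$, their theorem holds up
to the Johnson radius $1-\sqrt R$, and they asked whether it extends to the
capacity $1-R$. The strong form of the property used in proof systems is
{\it mutual correlated agreement} (\cite{WHIR}). Given words $u_0,u_1$ and a
number of errors $e$, a parameter $z$ is {\it exceptional} if $u_0+zu_1$
coincides with a codeword on a set of at least $n-e$ coordinates on which $u_0$
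and $u_1$ do not both coincide with codewords. The largest possible number of
exceptional parameters, divided by $q$, is the mutual correlated agreement
error. In general this number is at least of order $n$.

Below the Johnson radius, proximity gaps with $O(n)$ exceptions hold for every
evaluation set (\cite{BCHKS}). Goyal and Guruswami (\cite{GG}) reached capacity
with $O(n)$ exceptions for folded Reed--Solomon codes (see also \cite{JLR}) and
for Reed--Solomon codes with {\it random} evaluation points. The latter result
was refined in \cite{YZ}, \cite{GGSW1} and \cite{GGSW2}. Over prime fields
Jeronimo (\cite{Jer}), building on \cite{BCPZZ}, reached radius
$1-R-\varepsilon$ for every evaluation set, with $n^{O_\varepsilon(1)}$
exceptions. In large characteristic Dao, Kominers and Thaler obtained $O(n^2)$
in a range beyond the Johnson radius, while in characteristic two the same
authors and Zheng showed that no polynomial bound holds for all evaluation sets
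(see \cite[Section 1.2]{CWYZ} for both results). As far as we know, no explicit
Reed--Solomon code over a field of polynomial size was known to reach capacity
with $O(n)$ exceptions, or even, in characteristic two, with polynomially many.

In this paper we construct such codes and count their exceptional parameters
exactly. Fix an integer $L\ge1$ and $\varepsilon>0$. Our main result (Theorem
\ref{main}) gives, for every prime $p$ and all large $n$, an explicit set of $n$
points in a field of characteristic $p$ and size $(pn)^{O_{L,\varepsilon}(1)}$
with the following property. For every $k$ and every
\[
e\le \frac{L}{L+1}(n-k-\varepsilon n),
\]
a line has at most $L(e+1)$ exceptional parameters, and a curve of degree $s$
has at most $sL(e+1)$. On the other hand, if $k\ge 2$ and
$e\ge\frac{L-1}{L}(n-k)+1$, then {\it every} Reed--Solomon code with the same
$n,k,q$ has a line with at least $L(e+1)$ of them. So for a relative radius
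$0<\delta<1-R$ and large $n$, the error of our codes is exactly
\begin{equation}\label{formula}
\left\lfloor\frac{1-R}{1-R-\delta}\right\rfloor\cdot
\frac{\lfloor\delta n\rfloor+1}{q},
\end{equation}
provided that $(1-R)/(1-R-\delta)$ is not an integer. We are not aware of an
earlier exact value in this range, even for random codes. The exponent in the
field size is a very large constant (see subsection \ref{constants}).

The problem is related to the work of Libgober and Settepanella (\cite{LS}) on the
discriminantal arrangements of Manin and Schechtman (\cite{MS}). A word is a
parallel translate of an arrangement of $n$ hyperplanes, and the words close to
the code form a union of flats of the discriminantal arrangement. The idea of
\cite{LS} is that unexpected incidences among such flats are caused by a
{\it dependency} in the trace at infinity, a condition in which the translate
does not appear. In Gale dual form, it says that three hyperplanes of $\PP^r$,
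spanned by disjoint $r$-tuples of the given points, belong to a pencil
(\cite[Lemma 3.2 and Remark 4.5]{LS}). For points on a rational normal curve,
this means that three polynomials of degree $r$ in a pencil have $3r$ distinct
roots in the evaluation set. In coding theory this is a failure of the property
MDS(3), which at constant rate requires fields of exponential size (\cite{BDG}).
We therefore measure dependencies rather than exclude them. For our evaluation
sets, any bounded number of polynomials spanning a space of dimension $w$ have
at most about $wk$ roots, each root being counted with the rank of the
polynomials vanishing there (Theorem \ref{generic}). The count of exceptional
parameters follows from this inequality.

The closest construction is due to Alrabiah, Goyal and Guruswami (\cite{AGG}),
who obtained explicit Reed--Solomon codes over fields of polynomial size
achieving {\it list decoding} capacity with optimal list size. We know that work
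only through its description in \cite[Section 1.1]{CGGGRZ}, which concerns list
decoding alone. We have not compared the two constructions, and we claim nothing
new about list decoding. The linear relations arising there have integer
coefficients, whereas ours involve the parameters $z$, which are moved by the
Galois group. This difficulty is removed in Lemma \ref{extension} by a growth
argument of F\o lner type.

Several tools are borrowed. Evaluation points of distinct prime degrees were
used by Tamo, Ye and Barg (\cite{TYB}) for the repair problem, and conjugates of
the message polynomial by Guruswami and Xing (\cite{GX}). Our inequality is a
restricted form of the subspace design property, and the count of zeros of a
determinant in its proof is modelled on \cite{GK}. Lemmas \ref{lists} and
\ref{curve} and Proposition \ref{random} adapt arguments of Chen and Zhang
(\cite{CZ}), Goyal and Guruswami (\cite{GG}) and Guo and Zhang (\cite{GZ})
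respectively. All proofs are given in full.

The paper is arranged as follows. Section \ref{prelim} fixes the terminology and
describes the evaluation sets. In Section \ref{dependencies} we bound their
dependencies. Section \ref{count} contains the count of exceptional parameters.
In the last section we show that (\ref{formula}) also holds for random
evaluation sets in any finite field of size at least $cn^2$, prime fields
included.

\section{Preliminaries}\label{prelim}

\subsection{Reed--Solomon codes and discriminantal arrangements}

Let $\Omega$ be a field, let $A=\{\alpha_1,\dots,\alpha_n\}\subset\Omega$ be a
set of $n$ points and let $1\le k\le n$. We write $[n]=\{1,\dots,n\}$ and
$x_+=\max(x,0)$, and denote by $\Omega[X]_{<k}$ the space of polynomials of
degree less than $k$. The Reed--Solomon code consists of the words
$(f(\alpha_1),\dots,f(\alpha_n))$ with $f\in\Omega[X]_{<k}$.

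A word $y\in\Omega^n$ determines the hyperplanes $\{f: f(\alpha_j)=y_j\}$,
$j\in[n]$, of $\Omega[X]_{<k}$. Their trace at infinity depends only on $A$. For
$J\subset[n]$ let
\[
D_J=\{y\in\Omega^n:\ \text{some } f\in\Omega[X]_{<k}\text{ has }
f(\alpha_j)=y_j\text{ for all } j\in J\}.
\]
The subspaces $D_J$ with $|J|=k+1$ form the discriminantal arrangement, and
those with larger $J$ are among its flats (cf. \cite[Section 2]{LS}). A word is
within Hamming distance $e$ of the code if and only if it lies in some $D_J$
with $|J|\ge n-e$.

\subsection{Exceptional parameters}

\begin{definition}
Let $u(Z)=u_0+Zu_1+\dots+Z^su_s$ with $u_i\in\Omega^n$, and let $e\ge0$ be an
integer. An element $z\in\Omega$ is {\bf exceptional} if there is
$J\subset[n]$ with $|J|\ge n-e$ such that $u(z)\in D_J$, but $u_i\notin D_J$ for
some $i$. We denote by $N_s(A,k,e)$ the maximum, over all $u$, of the number of
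exceptional elements of $\Omega$.
\end{definition}

For $\Omega=\FF_q$, the mutual correlated agreement error at relative radius
$\delta$ is $N_1(A,k,\lfloor\delta n\rfloor)/q$. If $u(z)$ is within distance
$e$ of the code for more than $N_s(A,k,e)$ values of $z$, then one of these is
not exceptional, and the whole curve lies in a single $D_J$ with $|J|\ge n-e$.
This is the proximity gap.

\subsection{Evaluation sets in unions of subfields}

\begin{definition}\label{dispersed}
Let $K/F$ be a finite Galois extension. A set $A\subset K$ of $n$ points is
{\bf $(\theta,P)$-dispersed} over $F$ if

a) $\Gal(K/F)$ has a set of generators each of which moves at most $\theta n$
points of $A$, and

b) every point of $A$ has degree at least $P$ over $F$, and no two points of $A$
are conjugate over $F$.
\end{definition}

\begin{lemma}\label{construction}
For $0<\theta\le1$ and $P\ge 2$ there is $D=D(\theta,P)$ with the following
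property. If $n\ge\lceil2/\theta\rceil$ and $F=\FF_Q$ with $Q\ge n$, then there
are an extension $K/F$ with $6\le[K:F]\le D$ and a $(\theta,P)$-dispersed set
$A\subset K$ of $n$ points. Both can be constructed deterministically in time
$Q^{O(D)}$.
\end{lemma}

\begin{proof}
Let $d=\lceil2/\theta\rceil\ge2$, and let $p_1<\dots<p_d$ be the first $d$
primes which are at least $P$ and differ from the characteristic. Their product
$D'$ is at most the product $D$ of the first $d+1$ primes which are at least
$P$. Let $K=\FF_{Q^{D'}}$ and pick $\gamma_b\in\FF_{Q^{p_b}}\setminus F$ for
$b\in[d]$. Choose any subsets $A_b\subset F$ of size at most $\lceil n/d\rceil$
and of total size $n$, and put
\begin{equation}\label{points}
A=(\gamma_1+A_1)\cup\dots\cup(\gamma_d+A_d).
\end{equation}
All of this can be found by exhaustive search within the stated time.

The automorphisms $\tau_b:x\mapsto x^{Q^{D'/p_b}}$ generate $\Gal(K/F)$, since
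the integers $D'/p_b$ have no common factor. Each $\tau_b$ fixes $\gamma_c$ for
$c\ne b$, so it moves at most $\lceil n/d\rceil\le\theta n$ points. The points
of $\gamma_b+A_b$ have degree $p_b$, so points of different blocks are not
conjugate. Finally, suppose that $\sigma(\gamma_b+a)=\gamma_b+a'$ with
$a,a'\in F$. Then $\gamma_b=\sigma^{p_b}\gamma_b=\gamma_b+p_b(a'-a)$, whence
$a=a'$.
\end{proof}

\section{Dependencies of dispersed sets}\label{dependencies}

In this section we bound the number of roots which a family of polynomials of
small rank can have in a dispersed set. Linear relations over $F$ are treated
first, and arbitrary relations are then reduced to these.

\begin{notation}
The following are kept throughout the section.
\begin{itemize}
\item $A\subset K$ is $(\theta,P)$-dispersed over $F$, and $\Omega$ is any
extension of $K$.
\item A {\it generator} is a member of a fixed generating set as in Definition
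\ref{dispersed} a).
\item $\Gal(K/F)$ acts on $K(X)$ through the coefficients, with fixed field
$F(X)$, and on vectors coordinatewise.
\end{itemize}
\end{notation}

\begin{lemma}\label{rational}
Let $W\subset\Omega[X]_{<k}$ be an $F$-subspace of finite dimension $w$. For
$j\in[n]$ let $U_j\subset W$ be an $F$-subspace whose elements vanish at
$\alpha_j$. If at most $P$ of the subspaces $U_1,\dots,U_n$ are distinct, then
\[
\sum_{j=1}^n\dim_FU_j\le w(k-1)+\binom w2\theta n .
\]
\end{lemma}

We shall need the same kind of bound for dimensions over $\Omega$, and we give
it a name.

\begin{definition}\label{defgeneric}
A set $\{\alpha_1,\dots,\alpha_n\}$ in a field $\Omega$ is
{\bf $(m,\eta)$-generic} over $\Omega$ if, for every $1\le k\le n$ and every
family $(f_i)$ of at most $m$ polynomials in $\Omega[X]_{<k}$,
\begin{equation}\label{key}
\sum_{j=1}^n\dim_\Omega\langle f_i: f_i(\alpha_j)=0\rangle\le
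(k+\eta n)\,\dim_\Omega\langle f_i\rangle .
\end{equation}
\end{definition}

The bound on the size of the family is essential, since a pencil has a member
vanishing at any given point. The proof of Lemma \ref{rational} is easiest to
see for three members of a pencil, the situation of \cite{LS}.

\begin{example}
Let $P\ge3$ and let $f_1,f_2,f_3\in K[X]_{<k}$ be pairwise coprime and not all
constant, with $f_1+f_2+f_3=0$. If $f_1/f_2\notin F(X)$, then
$f_1\cdot\tau f_2-f_2\cdot\tau f_1\neq0$ for some generator $\tau$. This
polynomial vanishes at each root of $f_1f_2f_3$ in $A$ which is fixed by $\tau$.
So $f_1f_2f_3$ has at most $2(k-1)+\theta n$ roots in $A$. If
$f_1/f_2\in F(X)$, then after a common scaling all $f_i$ lie in $F[X]$. Each
root in $A$ then comes with all its conjugates, and $f_1f_2f_3$ has at most
$3(k-1)/P$ roots in $A$. The proof below combines these two arguments.
\end{example}

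\begin{proof}[\textbf{Proof of Lemma \ref{rational}}]
We shall use twice the fact that, for a square matrix $C$ over $K[X]$, the order
of vanishing of $\det C$ at $\alpha$ is at least the corank of $C(\alpha)$.

We argue by induction on $w$, the case $w=0$ being trivial. Choose a basis of
$W$ and so identify $W$ with the space $F^w$ of row vectors. Let $R_j$ be a
matrix over $F$ whose rows form a basis of $U_j$, chosen to depend only on the
subspace $U_j$. The column $f\in\Omega[X]^w$ formed by the basis of $W$
satisfies $R_jf(\alpha_j)=0$ for all $j$. Apply to the coefficients of $f$ a
$K$-linear map $\Omega\to K$ which does not annihilate all of them. We get a
nonzero column $g\in K[X]_{<k}^{\,w}$ with $R_jg(\alpha_j)=0$ for all $j$. Since
$R_j$ has entries in $F$, every $\sigma\in\Gal(K/F)$ satisfies
\begin{equation}\label{conjugate}
R_j(\sigma g)(\alpha_j)=0\quad\text{whenever}\quad\sigma\alpha_j=\alpha_j .
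\end{equation}

\smallskip
{\it Step 1: the span of the conjugates.}
Put $g_1=g$. Suppose that $g_1,\dots,g_i$ have been chosen. If some generator
$\tau$ sends some $g_l$, $l\le i$, outside their span over $K(X)$, put
$g_{i+1}=\tau g_l$. This stops with a basis $g_1,\dots,g_\rho$ of a Galois
stable subspace $N\subset K(X)^w$, where $1\le\rho\le w$. Here
$g_i=\sigma_ig$, and $\sigma_i$ is a product of at most $i-1$ generators. Let
$b_j$ be the number of $i$ with $\sigma_i\alpha_j\ne\alpha_j$. Then
\begin{equation}\label{moved}
\sum_jb_j\le\binom\rho2\theta n .
\end{equation}

The reduced echelon basis of $N$ is unique, so it is fixed by the Galois group
and lies in $F(X)^w$. Hence $N\cap F[X]^w$ is a submodule of $F[X]^w$ of rank
$\rho$. The quotient by it is torsion free, so it is a direct summand. Let $B$
be a $w\times\rho$ matrix whose columns are a basis of this submodule. Then $B$
has a left inverse over $F[X]$. Consequently $B(0)$ has rank $\rho$, and
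\[
(g_1,\dots,g_\rho)=BC
\]
for a $\rho\times\rho$ matrix $C$ over $K[X]$ with $\det C\ne0$. Let $\beta$ be
the largest degree of a $\rho\times\rho$ minor of $B$. Comparing maximal minors
gives
\begin{equation}\label{degrees}
\beta+\deg\det C\le\rho(k-1).
\end{equation}

\smallskip
{\it Step 2: ranks at the points of $A$.}
Let $r_j=\rk R_jB(\alpha_j)$. By (\ref{conjugate}), all but at most $b_j$
columns of $C(\alpha_j)$ lie in the kernel of $R_jB(\alpha_j)$, which has
dimension $\rho-r_j$. So $C(\alpha_j)$ has corank at least $r_j-b_j$, and
\begin{equation}\label{special}
\sum_jr_j\le\deg\det C+\sum_jb_j .
\end{equation}

\smallskip
{\it Step 3: ranks at the generic point.}
Let $\bar r_j\ge r_j$ be the rank of $R_jB$ over $F(X)$. Fix one of the matrices
$R$ occurring among the $R_j$, and let $\bar r$ be the rank of $RB$. Choose
$\bar r$ rows of $R$ whose products with $B$ are independent over $F(X)$.
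Complete them by $\rho-\bar r$ standard unit rows to a matrix $R'$ with
$\mu=\det(R'B)\ne0$. This is possible because the rows of $B$ span $F(X)^\rho$.
We have $\mu\in F[X]$, and $\deg\mu\le\beta$ by the Cauchy--Binet formula.

If $R_j=R$, then $R'B(\alpha_j)$ has corank at least $\bar r_j-r_j$. So $\mu$ is
divisible by the $(\bar r_j-r_j)$-th power of the minimal polynomial of
$\alpha_j$ over $F$, which is separable. These minimal polynomials are distinct
and have degree at least $P$. Hence
$\sum_{j:R_j=R}(\bar r_j-r_j)\le\beta/P$. There are at most $P$ matrices $R$, so
$\sum_j(\bar r_j-r_j)\le\beta$. Together with (\ref{moved}), (\ref{degrees}) and
(\ref{special}), this yields
\begin{equation}\label{genericranks}
\sum_j\bar r_j\le\rho(k-1)+\binom\rho2\theta n .
\end{equation}

\smallskip
{\it Step 4: induction.}
The subspace $W'=\{x\in F^w: xB(0)=0\}$ of $W$ has dimension $w-\rho$, and
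\[
\dim_F U_j-\dim_F(U_j\cap W')=\rk R_jB(0)\le\bar r_j .
\]
The induction hypothesis applies to $W'$ and the subspaces $U_j\cap W'$. Adding
it to (\ref{genericranks}) proves the lemma, since
$\binom\rho2+\binom{w-\rho}2\le\binom w2$.
\end{proof}

Lemma \ref{rational} does not give (\ref{key}) directly, because the
$F$-span of a family can have much larger dimension than its $\Omega$-span. We
get around this by multiplying the family by a finite dimensional $F$-subspace
of $\Omega$ which is almost stable under the coefficients of its relations.

\begin{lemma}\label{extension}
Let $m\ge1$ and $0<\eta\le1$. Choose an integer $h\ge1$ with
$(1+\eta/2)^h\ge H$, where $H=(h+1)^{m^2}$. If $\theta\le\eta/(2mH)$ and
$P\ge2^m$, then $A$ is $(m,\eta)$-generic over $\Omega$.
\end{lemma}

\begin{proof}
Consider a family $(f_i)$ as in Definition \ref{defgeneric}, numbered so that
$f_1,\dots,f_w$ is a basis of its $\Omega$-span. Write
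$f_i=\sum_{l\le w}c_{il}f_l$. Let $\Lambda_r\subset\Omega$ be the $F$-span of
the monomials of degree at most $r$ in the $c_{il}$, and let
$\lambda_r=\dim_F\Lambda_r$. There are at most $m^2$ coefficients $c_{il}$, so
$\lambda_0=1$ and $\lambda_h\le H$. By the choice of $h$, there is $r<h$ with
\[
\lambda_{r+1}\le(1+\eta/2)\lambda_r .
\]
Let $I_j=\{i:f_i(\alpha_j)=0\}$ and
$d_j=\dim_\Omega\langle f_i:i\in I_j\rangle$. Put
\[
W=\bigoplus_{l\le w}\Lambda_{r+1}f_l,\qquad U_j=\sum_{i\in I_j}\Lambda_rf_i .
\]
Since $c_{il}\Lambda_r\subset\Lambda_{r+1}$, we have $U_j\subset W$. Moreover
$\dim_FW=w\lambda_{r+1}\le mH$ and $\dim_FU_j\ge d_j\lambda_r$. The elements of
$U_j$ vanish at $\alpha_j$, and $U_j$ depends only on $I_j$, so at most $2^m$ of
these subspaces are distinct. Lemma \ref{rational} gives
\[
\lambda_r\sum_jd_j\le w\lambda_{r+1}\Big(k+\frac{mH\theta n}2\Big)
\le w\lambda_r\Big(1+\frac\eta2\Big)\Big(k+\frac{\eta n}4\Big)
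\le w\lambda_r(k+\eta n),
\]
where the last inequality uses $k\le n$. This is (\ref{key}).
\end{proof}

\begin{theorem}\label{generic}
For $m\ge1$ and $0<\eta\le1$ there are $D$ and $n_0$ with the following
property. For every prime $p$ and every $n\ge n_0$ one can construct,
deterministically in time $(pn)^{O(D)}$, a field $K$ of characteristic $p$ with
$n^6\le|K|\le(pn)^D$ and a set $A\subset K$ of $n$ points which is
$(m,\eta)$-generic over every extension of $K$.
\end{theorem}

\begin{proof}
Let $Q$ be the least power of $p$ with $Q\ge n$, so that $Q\le pn$. Apply Lemma
\ref{construction} with $\theta$ and $P$ as in Lemma \ref{extension}.
\end{proof}

\section{The number of exceptional parameters}\label{count}

In this section $A$ is any set of $n$ points in a field $\Omega$. The Galois
group plays no further role.

\begin{notation}
Fix $k$, $e$, $0<\eta\le1$ and $u(Z)=\sum_{i=0}^sZ^iu_i$, where $s\ge1$.
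\begin{itemize}
\item $t=n-e$ and $\kappa=k+\eta n$.
\item For $z\in\Omega$ and $f\in\Omega[X]_{<k}$, let
$S(z,f)=\{j:f(\alpha_j)=u(z)_j\}$. The pair $(z,f)$ is a {\it close point} if
$|S(z,f)|\ge t$.
\item A {\it code curve} is a polynomial $g(Z)=\sum_{i=0}^sZ^ig_i$ with
$g_i\in\Omega[X]_{<k}$. It {\it contains} $(z,f)$ if $g(z)=f$.
\item $S(g)$ is the set of $j$ with $g_i(\alpha_j)=(u_i)_j$ for all $i$. The
code curve $g$ is {\it heavy} if $|S(g)|\ge t-\eta n$.
\end{itemize}
\end{notation}

Clearly $S(g)\subset S(z,g(z))$ for every $z$. Since a nonzero polynomial of
degree at most $s$ has at most $s$ roots,
\begin{equation}\label{accident}
\text{each } j\notin S(g)\text{ lies in } S(z,g(z))
\text{ for at most } s\text{ values of } z .
\end{equation}

We begin with the lower bound, which holds for every evaluation set. The
principle that lists of codewords produce exceptional parameters also appears in
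\cite{GYXK}.

\begin{lemma}\label{lower}
Let $L\ge1$, $k\ge2$ and $\frac{L-1}L(n-k)+1\le e\le n-k-1$. If
$|\Omega|\ge(Ln)^2$, then $N_1(A,k,e)\ge L(e+1)$.
\end{lemma}

\begin{proof}
The assumption on $e$ gives $L(t-k+1)\le n-k$. So we can split $[n]$ into a set
$S_0$ of size $k-2$, sets $S_1,\dots,S_L$ of size $t-k+1$, and a remainder
$S_*$. Let $\pi=\prod_{j\in S_0}(X-\alpha_j)$. Let $V$ be the vector space of
tuples $x=(h_1,\dots,h_L,(y_j)_{j\in S_*})$ with $h_i\in\Omega[X]_{<2}$ and
$y_j\in\Omega$. Define a linear map $\omega:V\to\Omega^n$ by
\[
\omega(x)_j=\begin{cases}0,& j\in S_0,\\
\pi(\alpha_j)h_l(\alpha_j),& j\in S_l,\ 1\le l\le L,\\
\pi(\alpha_j)y_j,& j\in S_*.\end{cases}
\]
For $i\in[L]$ and $j\notin S_0\cup S_i$ put $J_{ij}=S_0\cup S_i\cup\{j\}$, a set
of size $t$, and
\[
\lambda_{ij}(x)=\omega(x)_j/\pi(\alpha_j)-h_i(\alpha_j).
\]
The word $\omega(x)$ agrees with $\pi h_i$ on $S_0\cup S_i$, which has
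$t-1\ge k$ elements. Hence $\omega(x)\in D_{J_{ij}}$ if and only if
$\lambda_{ij}(x)=0$.

There are $L(e+1)\le Ln$ forms $\lambda_{ij}$. Each is either
$y_j-h_i(\alpha_j)$, or $(h_l-h_i)(\alpha_j)$ with $j\in S_l$ and $l\neq i$.
They are nonzero and pairwise non-proportional, because evaluations at distinct
points are non-proportional on $\Omega[X]_{<2}$. A vector space over $\Omega$ is
not a union of $(Ln)^2$ proper subspaces. So we can choose first $x_1$ with all
$\lambda_{ij}(x_1)\ne0$, and then $x_0$ for which the elements
$z_{ij}=-\lambda_{ij}(x_0)/\lambda_{ij}(x_1)$ are distinct. Each $z_{ij}$ is
exceptional for the line $\omega(x_0)+Z\omega(x_1)$, with $J=J_{ij}$.
\end{proof}

The next two lemmas draw consequences from (\ref{key}). The first is the
argument of \cite{CZ}, stated with the union of the agreement sets. This form is
what makes the final count exact.

\begin{lemma}\label{lists}
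Let $A$ be $(m,\eta)$-generic. Let $f_1,\dots,f_c\in\Omega[X]_{<k}$ be distinct,
where $c\ge1$ and $\binom c2\le m$. Suppose that each $f_i$ agrees with the same
word $y$ on a set $S_i\subset[n]$. Then
\[
\sum_{i=1}^c(|S_i|-\kappa)\le|S_1\cup\dots\cup S_c|-\kappa .
\]
\end{lemma}

\begin{proof}
Let $I_j=\{i:j\in S_i\}$. The claim is equivalent to
$\sum_j(|I_j|-1)_+\le\kappa(c-1)$, which is trivial for $c=1$. Let $c\ge2$, and
let $w\ge1$ be the dimension of the affine span of the $f_i$. Choose $w+1$
affinely independent polynomials among them, and let $\Phi_r$ be the affine span
of the first $r+1$, with $\Phi_{-1}=\emptyset$. The sets
$T_r=\{i:f_i\in\Phi_r\setminus\Phi_{r-1}\}$, $0\le r\le w$, are nonempty and
partition $[c]$. Polynomials taken from distinct parts are affinely independent.

Suppose that $I_j$ meets $c_j$ parts. Then the differences $f_i-f_l$ vanishing
at $\alpha_j$ span a space of dimension at least $c_j-1$. So (\ref{key}),
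applied to the $\binom c2$ differences, gives $\sum_j(c_j-1)_+\le\kappa w$.
Using induction for each part, we obtain
\begin{align*}
\sum_j(|I_j|-1)_+&=\sum_j(c_j-1)_++\sum_r\sum_j(|I_j\cap T_r|-1)_+\\
&\le\kappa w+\kappa\sum_r(|T_r|-1)=\kappa(c-1).\qedhere
\end{align*}
\end{proof}

The second is a deterministic version of the curve decoding argument of
\cite{GG}.

\begin{lemma}\label{curve}
Let $M=\lceil s(s+1)/\eta^3\rceil$. Suppose that $t\ge\kappa+\eta n$ and that
$A$ is $(m,\eta)$-generic with $m\ge\binom M{s+2}$. Then among any $M$ close
points with distinct first coordinates, at least one lies on a heavy code curve.
\end{lemma}

\begin{proof}
Let $Y$ be such a set of close points. To $(z,f)\in Y$ attach the vector
$(1,z,\dots,z^s;f)\in\Omega^{s+1}\oplus\Omega[X]_{<k}$. For $T\subset Y$, let
$W_T$ be the space of polynomials $f$ such that $(0;f)$ is in the span of the
vectors of $T$, and let $\rho(T)=\dim W_T$. The linear relations among the
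vectors $(1,z,\dots,z^s)$ are spanned by those involving $s+2$ values of $z$,
and any $s+2$ values carry exactly one relation up to scaling. So $W_T$ is the
sum of the spaces $W_{T'}$ over $T'\subset T$ with $|T'|=s+2$, and each of these
has dimension at most one.

Put $T_j=\{(z,f)\in T:j\in S(z,f)\}$. Then $\sum_j|T_j|\ge t|T|$. Since
$u(Z)_j$ has degree at most $s$, the elements of $W_{T_j}$ vanish at $\alpha_j$.
Applying (\ref{key}) to generators of the spaces $W_{T'}$, we get
\begin{equation}\label{flats}
\sum_j\rho(T_j)\le\kappa\rho(T)\qquad\text{for all } T\subset Y.
\end{equation}

First let the vectors of $T$ form a basis of the span of those of $Y$. Then
$\rho(T_j)\ge|T_j|-s-1$, and (\ref{flats}) gives $t|T|-(s+1)n\le\kappa|T|$.
Therefore
\[
\rho(Y)+1\le|T|\le(s+1)/\eta .
\]

Now let $T\subset Y$ maximize $|T|/(\rho(T)+\eta)$. Then $T\neq\emptyset$, and
$|T_j|(\rho(T)+\eta)\le|T|(\rho(T_j)+\eta)$ for every $j$. Summing over $j$ and
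using (\ref{flats}), we find $t(\rho(T)+\eta)\le\kappa\rho(T)+\eta n$. Thus
$(t-\kappa)\rho(T)<\eta n$, which forces $\rho(T)=0$. This means that some linear
map sends $(1,z,\dots,z^s)$ to $f$ for all $(z,f)\in T$, that is, $T$ lies on a
code curve $g$. By maximality,
\[
|T|\ge\frac{\eta M}{\rho(Y)+\eta}\ge\frac{\eta^2M}{s+1}\ge\frac s\eta .
\]
By (\ref{accident}) we have $t|T|\le|S(g)|\,|T|+sn$, so $g$ is heavy.
\end{proof}

We can now state the main result of the paper.

\begin{theorem}\label{main}
Let $L,s\ge1$ be integers, let $0<\varepsilon<1$ and put $\eta=\varepsilon/4$.
There are $m$, $D$ and $n_0$, depending only on $L,s,\varepsilon$, such that the
following holds for all $n\ge n_0$ and all integers $k\ge1$ and $e$ with
\begin{equation}\label{radius}
0\le e\le\frac L{L+1}(n-k-\varepsilon n).
\end{equation}

1. If a set $A$ of $n$ points is $(m,\eta)$-generic over $\Omega$, then
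$N_s(A,k,e)\le sL(e+1)$.

2. Suppose in addition that $s=1$, $k\ge2$, $e\ge\frac{L-1}L(n-k)+1$ and
$|\Omega|\ge(Ln)^2$. Then $N_1(A,k,e)=L(e+1)$, and no set of $n$ points of
$\Omega$ gives a smaller value.

3. For every prime $p$ one can construct, deterministically in time
$(pn)^{O(D)}$, a field $K$ of characteristic $p$ with $(Ln)^2\le|K|\le(pn)^D$
and a set $A\subset K$ of $n$ points, independent of $k$ and $e$, to which parts
1 and 2 apply over $K$ and over every extension of $K$.
\end{theorem}

\begin{proof}
Let $M$ be as in Lemma \ref{curve} and let
$m=\max\{\binom M{s+2},\binom{L+1}2\}$. Take $D$ and $n_0$ from Theorem
\ref{generic}, and increase $n_0$ so that $n_0>s\binom{L+1}2$ and
$n_0\ge(s+1)M/\varepsilon$. Part 3 then follows from Theorem \ref{generic}, and
part 2 follows from part 1 and Lemma \ref{lower}. It remains to prove part 1.

From (\ref{radius}) we get $t-k\ge\varepsilon n$, so Lemma \ref{curve} applies.
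We also get $(L+1)(t-k)\ge n-k+L\varepsilon n$. Since
$2(L+1)\eta\le L\varepsilon$, it follows that
\begin{equation}\label{toomany}
(L+1)(t-\eta n-\kappa)\ge n-k>n-\kappa .
\end{equation}
For each exceptional $z$ choose a set $J$ as in the definition, and a polynomial
$f_z\in\Omega[X]_{<k}$ agreeing with $u(z)$ on $J$. We call $(z,f_z)$ an
exceptional point. It is a close point, and $S(z,f_z)\not\subset S(g)$ for every
code curve $g$, since otherwise all $u_i$ would lie in $D_J$.

\smallskip
{\it A code curve $g$ contains at most $s(e+1)$ exceptional points.}
Let $a=|S(g)|$. For each exceptional point on $g$, the set $S(z,f_z)$ has at
least $\max(1,t-a)$ elements outside $S(g)$. By (\ref{accident}), the number of
these points is at most
\[
\frac{s(n-a)}{\max(1,t-a)}=\frac{s\,(e+(t-a))}{\max(1,t-a)}\le s(e+1).
\]

\smallskip
{\it There are at most $L$ heavy code curves.}
Let $g^1,\dots,g^c$ be distinct code curves, with $1\le c\le L+1$. Since
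$|\Omega|\ge n>s\binom{L+1}2$, there is $z_0\in\Omega$ at which their values are
distinct. Lemma \ref{lists}, applied to these values and the word $u(z_0)$,
gives
\begin{equation}\label{union}
\sum_{i=1}^c(|S(g^i)|-\kappa)\le|S(g^1)\cup\dots\cup S(g^c)|-\kappa .
\end{equation}
For $L+1$ heavy curves this contradicts (\ref{toomany}).

\smallskip
{\it If there are exactly $L$ heavy code curves, then every close point lies on
one of them.}
Suppose that a close point $(z,f)$ does not. Let $h_1,\dots,h_c$ be the distinct
values of the heavy curves at $z$. They all differ from $f$. Let $S_i$ be the
union of the sets $S(g)$ over the heavy curves with $g(z)=h_i$, and let $L_i$ be
the number of these curves. Then $h_i$ agrees with $u(z)$ on $S_i$, and
(\ref{union}) gives $|S_i|-\kappa\ge L_i(t-\eta n-\kappa)$. By Lemma \ref{lists}
for $h_1,\dots,h_c,f$,
\[
L(t-\eta n-\kappa)+(t-\kappa)\le n-\kappa,
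\]
which again contradicts (\ref{toomany}).

\smallskip
This proves part 1 when there are $L$ heavy curves. Suppose that there are at
most $L-1$. By Lemma \ref{curve}, fewer than $M$ exceptional points lie on none
of them. So there are fewer than $s(L-1)(e+1)+M$ exceptional points, which is
enough if $e\ge M$.

Finally let $e<M$. We may assume that there are at least $s+1$ exceptional
points. By interpolation, some code curve $g$ contains $s+1$ of them. By
(\ref{accident}), $S(g)$ contains the intersection of their sets $S(z,f_z)$, so
$|S(g)|\ge n-(s+1)e$. For any close point $(z,f)$, the polynomials $f$ and
$g(z)$ then agree in at least $t-(s+1)e\ge k+\varepsilon n-(s+1)M\ge k$ points,
and so they are equal. Thus all exceptional points lie on $g$, and there are at
most $s(e+1)$ of them.
\end{proof}

\begin{corollary}\label{exact}
Fix a prime $p$, a rate $0<R<1$ and a radius $0<\delta<1-R$. For all large $n$
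one can construct, deterministically in time $n^{O(1)}$, a Reed--Solomon code of
length $n$ and dimension $\lfloor Rn\rfloor$, over a field of characteristic $p$
and size $q=n^{O(1)}$, whose mutual correlated agreement error at radius
$\delta$ is at most {\rm(\ref{formula})}. If $(1-R)/(1-R-\delta)$ is not an
integer, then the error equals {\rm(\ref{formula})}, and this is the minimum
over all Reed--Solomon codes with the same length, dimension and field.
\end{corollary}

\begin{proof}
Let $L=\lfloor(1-R)/(1-R-\delta)\rfloor$. Then
$\frac{L-1}L(1-R)\le\delta<\frac L{L+1}(1-R)$, and the first inequality is strict
when the quotient is not an integer. Apply Theorem \ref{main} with $s=1$,
$e=\lfloor\delta n\rfloor$ and a small enough $\varepsilon$.
\end{proof}

\subsection{Size of the field}\label{constants}

For fixed $s$, the number $m$ is polynomial in $L/\varepsilon$. The number of
blocks in (\ref{points}) is then exponential in a polynomial of $L/\varepsilon$,
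and $D$ is doubly exponential. The construction is therefore far from practical
field sizes, and it says nothing about a prescribed evaluation set such as a
single subgroup. We do not know whether there are explicit $(m,\eta)$-generic
sets in prime fields of polynomial size, or in fields of size $O(n^c)$ with $c$
independent of $m$ and $\eta$.

\section{Random evaluation sets}

Both restrictions on the field disappear if the points are chosen at random. We
use a dispersed set to show that certain minors are not identically zero, and
then follow the exposure argument of \cite{GZ}. Related transfer theorems for
local properties of random Reed--Solomon codes are in \cite{LMS} and
\cite{GGSW1}.

\begin{proposition}\label{random}
For $m\ge1$ and $0<\eta\le1$ there are $c$ and $n_0$ with the following
property. If $n\ge n_0$ and $q\ge cn^2$, then a uniformly random sequence
$\alpha=(\alpha_1,\dots,\alpha_n)$ of distinct elements of $F=\FF_q$ is
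$(m,\eta)$-generic over $F$ with probability at least $1-2^{-n}$.
\end{proposition}

\begin{proof}
A {\it pattern} consists of $k\in[n]$, $w\in[m]$ and subspaces
$U_1,\dots,U_n\subset F^w$, at most $2^m$ of them distinct, such that every
nonzero $F$-linear map $\varphi$ defined on $F^w$ satisfies
\begin{equation}\label{stable}
\sum_j\dim_F\varphi(U_j)>(k+\eta n)\dim_F\varphi(F^w).
\end{equation}
There are at most $nm\,q^{C}2^{mn}$ patterns, where $C=m^22^m$. Given a pattern,
let $R_j$ be a matrix whose rows form a basis of $U_j$. For $J\subset[n]$, let
$M_J(x_1,\dots,x_n)$ be the matrix of the linear system
\[
R_jg(x_j)=0,\qquad j\notin J,
\]
whose unknowns are the coefficients of a column $g$ of $w$ polynomials of degree
less than $k$. We say that $\alpha$ {\it realizes} the pattern if
$M_\emptyset(\alpha)$ has a nonzero kernel.

If (\ref{key}) fails for some family $(f_i)$, then $\alpha$ realizes a pattern.
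Indeed, put $V_j=\langle f_i:f_i(\alpha_j)=0\rangle$, and choose a minimal
subspace $W\subset\langle f_i\rangle$ with
$\sum_j\dim(V_j\cap W)>(k+\eta n)\dim W$. Identify $W$ with $F^w$ and put
$U_j=V_j\cap W$. Minimality, applied to $\ker\varphi$, gives (\ref{stable}), and
the basis of $W$ is a nonzero solution of the system.

Fix a pattern. We claim that $M_J$ has full column rank over
$F(x_1,\dots,x_n)$ whenever $|J|\le\eta n/2$. Substitute for the $x_j$ the
points of an $(\eta/m,2^m+1)$-dispersed set in an extension $K$ of $F$, given by
Lemma \ref{construction}. A nonzero solution $g$ over $K$ would give a nonzero
$F$-linear map $\varphi:F^w\to K[X]_{<k}$, $\varphi(v)=vg$. Apply Lemma
\ref{rational} to its image, with the subspaces $\varphi(U_j)$ for $j\notin J$
and $0$ for $j\in J$. We get
\[
\sum_{j\notin J}\dim_F\varphi(U_j)\le(k+\eta n/2)\dim_F\varphi(F^w).
\]
This contradicts (\ref{stable}) and proves the claim. For each such $J$ fix a
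nonzero maximal minor $\Delta_J$ of $M_J$. It has degree at most $mn$ in each
variable, and it does not involve $x_j$ for $j\in J$.

Suppose that $\alpha$ realizes the pattern. Then all $\Delta_J$ vanish at
$\alpha$. Let $h=\lfloor\eta n/2\rfloor+1$ and define $j_1,\dots,j_h$
recursively: $j_i$ is the least $j$ such that the substitution
$x_1=\alpha_1,\dots,x_j=\alpha_j$ makes $\Delta_{\{j_1,\dots,j_{i-1}\}}$
identically zero. These indices are distinct. For a prescribed sequence
$j_1,\dots,j_h$, the $i$-th of these conditions depends only on
$\alpha_1,\dots,\alpha_{j_i}$. Given $\alpha_1,\dots,\alpha_{j_i-1}$, it has
probability at most $mn/(q-n)\le2mn/q$. Exposing the points in order and summing
over at most $n^h$ sequences, we see that the pattern is realized with
probability at most $(2mn^2/q)^h$.

Write $q=2mn^2y$, and choose $c$ so that $y\ge2^{4(m+2)/\eta}$. For
$n\ge4C/\eta$, the probability that some pattern is realized is at most
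\[
nm(2mn^2)^C\,2^{mn}\,y^{C-\eta n/2}\le nm(2mn^2)^C4^{-n},
\]
which is at most $2^{-n}$ for large $n$.
\end{proof}

\begin{theorem}
For $L,s,\varepsilon$ as in Theorem \ref{main} there are $c$ and $n_0$ with the
following property. If $n\ge n_0$ and $q\ge cn^2$ is any prime power, then with
probability at least $1-2^{-n}$ a uniformly random set $A$ of $n$ points of
$\FF_q$ satisfies the conclusions of parts 1 and 2 of Theorem \ref{main} over
$\FF_q$, simultaneously for all $k$ and $e$ allowed there.
\end{theorem}

\begin{proof}
Apply Proposition \ref{random} with the $m$ and $\eta$ of Theorem \ref{main},
and increase $c$ so that $c\ge L^2$.
\end{proof}

In particular, let $R$ and $\delta$ be as in Corollary \ref{exact}, with
$(1-R)/(1-R-\delta)$ not an integer. Then for all large $n$ and all prime powers
$q\ge cn^2$, the least mutual correlated agreement error of a Reed--Solomon code
of length $n$ and dimension $\lfloor Rn\rfloor$ over $\FF_q$ is given by
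(\ref{formula}).

\begin{thebibliography}{99}

\bibitem{AGG} O. Alrabiah, R. Goyal, V. Guruswami, ECCC preprint on
deterministic constructions of Reed--Solomon codes (2026), cited after
\cite[Section 1.1]{CGGGRZ}.

\bibitem{WHIR} G. Arnon, A. Chiesa, G. Fenzi, E. Yogev, {\it WHIR:
Reed--Solomon proximity testing with super-fast verification}, EUROCRYPT 2025.

\bibitem{BCHKS} E. Ben-Sasson, D. Carmon, U. Hab\"ock, S. Kopparty, S. Saraf,
{\it On proximity gaps for Reed--Solomon codes}, ECCC TR25-169.

\bibitem{BCIKS} E. Ben-Sasson, D. Carmon, Y. Ishai, S. Kopparty, S. Saraf,
{\it Proximity gaps for Reed--Solomon codes}, J. ACM 70 (2023), no. 5, Art. 31.

\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng,
{\it Algorithmic list decoding of Reed--Solomon codes up to capacity},
arXiv:2609.08005.

\bibitem{BDG} J. Brakensiek, M. Dhar, S. Gopi, {\it Improved field size bounds
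for higher order MDS codes}, arXiv:2212.11262.

\bibitem{CGGGRZ} A. Chatterjee, S. Ghosh, Z. Guo, R. Gurjar, R. Raj, Z. Zhang,
{\it Deterministic constructions of Reed--Solomon codes beyond the Johnson
bound}, arXiv:2610.31922.

\bibitem{CZ} Y. Chen, Z. Zhang, {\it Explicit folded Reed--Solomon and
multiplicity codes achieve relaxed generalized Singleton bounds}, STOC 2025.

\bibitem{CWYZ} A. Chiesa, G. Weissenberg, E. Yogev, K. Z. Zheng, {\it Affine
combiners for Reed--Solomon proximity gaps}, arXiv:2611.15128.

\bibitem{GYXK} Y. Gao, H. Yang, Y. Xu, H. Kan, {\it List-decoding
counterexamples yield lower bounds on mutual correlated agreement error},
arXiv:2607.10572.

\bibitem{GG} R. Goyal, V. Guruswami, {\it Optimal proximity gaps for
subspace-design codes and (random) Reed--Solomon codes}, ECCC TR25-166.

\bibitem{GGSW1} R. Goyal, V. Guruswami, Y. Sun, M. Wootters, {\it Locality of
curve-decoding and improved proximity gaps}, arXiv:2607.08516.

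\bibitem{GGSW2} R. Goyal, V. Guruswami, Y. Sun, M. Wootters, {\it Improved LCL
equivalences and curve decoding alphabet sizes}, arXiv:2610.38862.

\bibitem{GZ} Z. Guo, Z. Zhang, {\it Randomly punctured Reed--Solomon codes
achieve the list decoding capacity over polynomial-size alphabets}, FOCS 2023.

\bibitem{GK} V. Guruswami, S. Kopparty, {\it Explicit subspace designs},
Combinatorica 36 (2016), 161--185.

\bibitem{GX} V. Guruswami, C. Xing, {\it List decoding Reed--Solomon,
algebraic-geometric, and Gabidulin subcodes up to the Singleton bound}, STOC
2013.

\bibitem{Jer} F. G. Jeronimo, {\it Algorithmic list decoding at capacity and
optimal proximity gaps for Reed--Solomon codes}, arXiv:2609.05870.

\bibitem{JLR} F. G. Jeronimo, L. Liu, P. Rajpal, {\it Optimal proximity gap for
folded Reed--Solomon codes via subspace designs}, arXiv:2601.10047.

\bibitem{LMS} M. Levi, J. Mosheiff, N. Shagrithaya, {\it Random Reed--Solomon
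codes and random linear codes are locally equivalent}, arXiv:2406.02238.

\bibitem{LS} A. Libgober, S. Settepanella, {\it Strata of discriminantal
arrangements}, arXiv:1601.06475.

\bibitem{MS} Yu. I. Manin, V. V. Schechtman, {\it Arrangements of hyperplanes,
higher braid groups and higher Bruhat orders}, Adv. Stud. Pure Math. 17 (1989),
289--308.

\bibitem{TYB} I. Tamo, M. Ye, A. Barg, {\it Optimal repair of Reed--Solomon
codes: achieving the cut-set bound}, FOCS 2017.

\bibitem{YZ} C. Yuan, R. Zhu, {\it A syndrome-space approach to proximity gaps
and correlated agreement for random linear codes and random Reed--Solomon
codes}, arXiv:2605.07595.

\end{thebibliography}

\end{document}
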